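# The Eyring–Kramers law without reversibility: From diffusions to 2D singular stochastic PDEs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an Eyring–Kramers law for non-gradient systems with small additive white noise. The result covers diffusions in $\mathbb R^n$ and reaction–diffusion systems on the torus in one and two dimensions, including Wick-renormalised equations. It requires neither an explicit invariant measure nor a smooth quasipotential. For diffusions with a smooth transverse decomposition it gives the formula conjectured by Bouchet and Reygner. The proof carries the Laplace method on model space of Friz and Klose over to an infinite time horizon, where we apply it to a Melnikov function of the enhanced noise.

## I Introduction

### I.1 History and relation to other work

Freidlin–Wentzell theory [FW] says that a system with noise of size $\varepsilon$ leaves a stable equilibrium after a time $\exp((S+o(1))/\varepsilon^2)$. The rescaled time is asymptotically exponential [Day]. An Eyring–Kramers law identifies the constant in front of the exponential.

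For gradient diffusions this constant was established in [BEGK] and, in spectral form, in [HKN]. Gradient stochastic PDEs were treated in [BG, Ba] in one dimension and in [BDW, TW2] in two. Brooks and Di Gesù [BD] recently gave a general infinite-dimensional result for gradient systems. All these works use the Gibbs form of the invariant measure, as do the non-reversible results [LMS, LM, LS, BLM].

For a general drift the invariant measure is unknown. Bouchet and Reygner [BR] derived a prefactor by formal WKB analysis, assuming a smooth quasipotential. It contains an integral along the whole optimal path. Related formal computations, also for stochastic PDEs, appear in [GSV]. Le Peutrec, Michel and Nectoux [LMN] proved a non-Gibbsian formula for exit through a non-characteristic boundary, which excludes passage through a saddle. To our knowledge the Bouchet–Reygner formula has remained open, and no Eyring–Kramers law has been proved for a non-Gibbsian stochastic PDE. A further obstacle is that the quasipotential need not be smooth at the saddle [MS].

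We work on the space of noises, where the reference measure is always Gaussian. Building on Azencott [Az] and Ben Arous [BA], Friz and Klose [FK] developed a Laplace method for the renormalised generalised parabolic Anderson model. It has four steps:

1. Localise the enhanced noise, or *model*, near the optimal control.
2. Apply the Cameron–Martin theorem.
3. Taylor expand, with errors measured in a homogeneous norm that has Gaussian tails.
4. Deduce exponential integrability of the quadratic term from non-degeneracy.

We follow this scheme. Our optimal path takes infinite time, the event of interest is decided at time $+\infty$, and time shifts produce a zero mode. We handle the first two points with a Melnikov function, constructed as in Palmer's work [Pa]. For the third we use the collective coordinate of instanton calculus [Co].

### I.2 The equation and its action

Let $d\in\{0,1,2\}$ and let $\mathbb T^d$ be the unit torus, a point if $d=0$. We write $\Delta$ for a fixed positive multiple of the Laplacian. Consider
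$$\partial_tu=\Delta u+{:}f(u){:}+\varepsilon\xi ,\qquad u(t,x)\in\mathbb R^n,\tag{I.1}$$
where $\xi$ is space-time white noise. For $d\le1$, the map $f:\mathbb R^n\to\mathbb R^n$ is smooth and the colons play no role. For $d=2$, it is a polynomial and the colons denote Wick ordering. The state space $E$ is $C(\mathbb T^d)$ for $d\le1$ and a Hölder space of small negative order for $d=2$; see Appendix A. We fix a bounded open set $G\subset E$ and let $\tau_\varepsilon$ be the first exit time from $G$.

Let $\mathcal H=L^2(\mathbb R\times\mathbb T^d;\mathbb R^n)$, with norm $\|\cdot\|$, pairing $\langle\cdot,\cdot\rangle$ and shifts $\theta_tk=k(\cdot-t)$. A control $k\in\mathcal H$ has cost $\frac12\|k\|^2$ and drives
$$\partial_tu=\Delta u+f(u)+k.\tag{I.2}$$
Given a linearly stable equilibrium $a\in G$, let $u^k$ be the unique solution with $u^k(-\infty)=a$. We say that a solution *escapes* unless it stays in $G$ and tends to $a$. Set
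$$S=\inf\{\tfrac12\|k\|^2: u^k\text{ escapes}\}>0 .$$

### I.3 Main results

**Theorem 1 (Eyring–Kramers law).** *Assume the following.*

* **(H1)** *The points $a,b\in G$ are equilibria. The spectrum of $\Delta+Df(a)$ lies in $\{\mathrm{Re}<0\}$. So does that of $\Delta+Df(b)$, except for an algebraically simple eigenvalue $\lambda>0$. One branch of the unstable manifold of $b$ stays in $G$ and tends to $a$. The other leaves $\bar G$.*
* **(H2)** *The infimum $S$ is attained at a control $h$, unique up to time shifts. The path $\gamma=u^h$ stays in $G$ and tends to $b$.*
* **(H3)** *For $k\perp h$, let $Y^k$ be the bounded solution of $\partial_tY=(\Delta+Df(\gamma))Y+k$. Then, unless $k\in\mathbb R\dot h$,*
$$Q(k):=\|k\|^2-\langle h,D^2f(\gamma)[Y^k,Y^k]\rangle>0 .$$

*Let $u(0)$ be a point whose noiseless solution does not escape. Then $Ke^{-S/\varepsilon^2}\tau_\varepsilon$ converges in law, as $\varepsilon\to0$, to an exponential variable of mean one, where*
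$$K=\frac{\|\dot h\|}{2\pi\|h\|}\,\mathbb E\exp\Big(\tfrac12\big\langle h,D^2f(\gamma)\,{:}Y^\circ\otimes Y^\circ{:}\big\rangle\Big)\in(0,\infty).\tag{I.3}$$
*Here $Y^\circ$ is the solution of subexponential growth of the linear equation in (H3), driven by the projection $\xi^\circ$ of $\xi$ onto $\{h,\dot h\}^\perp$. Its square is renormalised with the constant used in (I.1).*

*Assume in addition:*

* **(H4)** *For some $S_0<S$, every point of $\bar G$ can be steered, at cost less than $S_0$, arbitrarily close to $a$ or out of $\bar G$.*

*Then $\mathbb E\tau_\varepsilon=(1+o(1))K^{-1}e^{S/\varepsilon^2}$.*

The existence of $\dot h$, $Y^k$ and $Y^\circ$ follows from (H1) and (H2); see Section 2. Hypotheses (H2) and (H3) are the usual uniqueness and non-degeneracy conditions of the Laplace method, taken modulo time shifts. Hypothesis (H4) excludes deeper traps. For diffusions with a transverse decomposition, we can verify all four and evaluate $K$.

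**Theorem 2 (Bouchet–Reygner formula).** *Let $d=0$ and $f=-\nabla U+\ell$, with $U,\ell$ smooth and $\ell\cdot\nabla U=0$. Suppose that the only critical points of $U$ in $\bar G$ are a non-degenerate minimum $a$ and a non-degenerate saddle $b$ of index one. Let $\mathcal W$ be the component of $\{U<U(b)\}$ containing $a$. Suppose that $b\in\overline{\mathcal W}\subset G$ and that one branch of the unstable manifold of $b$ leaves $\bar G$.*

*Then (H1)–(H4) hold, $\gamma$ is the orbit of $\nabla U+\ell$ from $a$ to $b$, and for $u(0)$ as in Theorem 1,*
$$\mathbb E\tau_\varepsilon\sim\frac{2\pi}{\lambda}\sqrt{\frac{|\det\nabla^2U(b)|}{\det\nabla^2U(a)}}\;\exp\Big(\int_{\mathbb R}\operatorname{div}\ell(\gamma(t))\,dt\Big)\,e^{2(U(b)-U(a))/\varepsilon^2}.$$

**Remark.** For a double well one takes $G$ to be a large ball with a small closed ball around the second minimum removed. When $\operatorname{div}\ell=0$, the formula is that of [LS].

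### I.4 Scope

We treat additive noise only, whereas [BR] also allows state-dependent diffusion matrices. We do not treat $d=3$. Appendix B verifies (H1)–(H4) for a family of non-gradient singular systems.

### I.5 Organisation of the article

* **(1) Localisation.** An escape forces the model to be close to a time shift of the lift of $h$.
* **(2) Taylor expansion.** Near this lift, the sign of a smooth function $\Lambda$ decides whether the solution exits. We expand $\Lambda$ in $\varepsilon$.
* **(3) Local analysis.** We compute the rate of the event $\{\Lambda>0\}$. This is where (H3) enters.
* **(4), (5)** contain the proofs of Theorems 1 and 2.

The notation and facts (A1)–(A4) of Appendix A are used throughout. We put $L=|\log\varepsilon|^2$ and $M=1/\varepsilon$.

## 1 Localisation around the optimal control

For $\eta>0$ and $j\in\mathbb Z$, let $\mathcal G_j$ be the event that $\delta_\varepsilon\mathbf Z=T_k\mathbf w$ for some control $k$ and model $\mathbf w$ with
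$$\tfrac12\|k\|^2\le S+\eta,\qquad |\!|\!|\mathbf w(t)|\!|\!|\le\sqrt\varepsilon\,\max\Big(1,\frac{|t-jM|}{3M}\Big)\quad(t\in\mathbb R).$$

**Lemma 1.1.** *For small $\varepsilon$, $\ \mathbb P(\mathcal G_j^c)\le e^{-(S+\eta)/\varepsilon^2}$.*

*Proof.* By the Gaussian tails in (A2), the second condition holds for $\mathbf w=\delta_\varepsilon\mathbf Z$ with probability at least $1/2$. Enlarge this event by the Cameron–Martin ball of radius $\sqrt{2(S+\eta)}/\varepsilon$. By (A2) the enlargement lies in $\mathcal G_j$, and Borell's inequality applies. ∎

**Lemma 1.2.** *For every $\varrho>0$ there is $\delta>0$ with the following property. Suppose $\|u(0)-a\|_E\le\delta$, and $k$ is supported in $t\ge0$, costs at most $S+\delta$ and makes the solution of (I.2) escape. Then $\|k-\theta_th\|\le\varrho$ for some $t$.*

*Proof.* Take escaping solutions $u_j$ with $u_j(0)\to a$ and with costs whose upper limit is at most $S$. Let $s_j$ be the first time at which $\|u_j-a\|_E=r_1$; it is finite by (A4). Along a subsequence, $\theta_{-s_j}k_j$ converges weakly to some $k$. By (A1), (A3) and (A4), the shifted solutions converge locally to $u^k$, and $k$ spends at least $c_0$ before time $0$.

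If $u^k$ escapes, then $k$ costs at least $S$. It is therefore a shift of $h$, and the convergence is strong.

Otherwise choose $t_j\to\infty$ so slowly that $u_j$ stays in $G$ until $s_j+t_j$ and $u_j(s_j+t_j)\to a$. Restarting there gives an escaping sequence whose costs have upper limit at most $S-c_0$. Repeating the argument finitely often produces an escaping limit of cost less than $S$, or a negative cost. Both are impossible. ∎

For a solution $v$ driven by a model $\mathbf z$, call $t$ a *$\delta$-rest time* if $\|v(t)-a\|_B\le\delta$ and $|\!|\!|\mathbf z(t)|\!|\!|\le\delta$.

**Proposition 1.3.** *Let $\varrho>0$. For every sufficiently small $\delta>0$ there are $\delta',R>0$ such that the following holds. Let $\mathbf z=T_k\mathbf w$ with $\frac12\|k\|^2\le S+\delta$ and $|\!|\!|\mathbf w|\!|\!|\le\delta'$ on $[0,R]$, and let $0$ be a $\delta$-rest time. Then either $u$ stays in $G$ up to a $\delta$-rest time in $[1,R]$, or $\|k-\theta_th\|\le\varrho$ for some $|t|\le R$.*

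*Proof.* Fix $\delta$ and suppose there are counterexamples with $\delta'_j\to0$ and $R_j\to\infty$. We may assume that $k_j\rightharpoonup k$ and that $u_j(0)$ converges in $E$ to a point within $C\delta$ of $a$. The limiting solution solves (I.2).

If it did not escape, a fixed late time would be a $\delta$-rest time for all large $j$, with $u_j$ in $G$ until then. So it escapes. By Lemma 1.2, $k1_{t\ge0}$ is close to some $\theta_th$, with an error that vanishes with $\delta$. The cost bound then makes $k1_{t<0}$ small as well. Hence
$$\limsup_j\|k_j-\theta_th\|^2\le 4S+2\delta-2\langle k,\theta_th\rangle<\varrho^2$$
for small $\delta$, a contradiction. ∎

## 2 Taylor expansion of the Melnikov function

### 2.1 Construction

Write $\mathbf h=\mathcal L(h)$, $v_*=\gamma-Z^h$ and $\mathcal A(t)=\Delta+Df(\gamma(t))$. The operator $Df(\gamma)=D_vF(v_*,\mathbf h)$ converges in $\mathcal L(B,B')$ to $Df(a)$ and $Df(b)$ as $t\to\mp\infty$. A function has *growth* $\vartheta$ if its norm is $O(e^{\vartheta|t|})$.

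**Lemma 2.1.** *There are $\vartheta>0$ and a solution $p\ne0$ of $-\partial_tp=\mathcal A^*p$, decaying like $e^{-4\vartheta|t|}$, with the following property. Let $0\le\vartheta'\le3\vartheta$ and let $r:\mathbb R\to B'$ have growth $\vartheta'$. Then $\partial_ty=\mathcal Ay+r$ has a $B$-valued solution of growth $\vartheta'$ if and only if $\langle p,r\rangle=0$. This solution is unique and depends boundedly on $r$. As $t\to\infty$, the direction of $p(t)$ tends to that of the left unstable eigenvector at $b$.*

*Proof.* Exponential dichotomies persist under small perturbations in $\mathcal L(B,B')$, and their projections vary continuously [He, §7.6]. By (H1), the evolution is exponentially stable on some $(-\infty,-t_0]$. On $[t_0,\infty)$ it has a dichotomy with a one-dimensional unstable space. Choose $4\vartheta$ below the dichotomy exponents.

There is then exactly one solution of the required growth on $(-\infty,t_0]$. It keeps this growth on $[t_0,\infty)$ exactly when one linear condition holds. Let $p$ be the decaying adjoint solution on $[t_0,\infty)$, continued backwards. It decays at $-\infty$ by stability, and variation of constants identifies the condition as $\langle p,r\rangle=0$. ∎

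Let $e_+$ be the right unstable eigenvector at $b$. For a large time $t_*$, fixed in Proposition 2.2, set $e=c_*1_{[t_*,t_*+1]}e_+$ with $c_*$ such that $\langle p,e\rangle=1$. The map
$$(y,\mu)\mapsto(\partial_t-\mathcal A)y+\mu e$$
is invertible for each growth $\vartheta'\in[0,3\vartheta]$. It remains so if $Df(\gamma)$ is perturbed by an operator that is uniformly small in $\mathcal L(B,B')$.

By the implicit function theorem, for $\mathbf z$ near $\mathbf h$ in $L^\infty(\mathbb R;\mathbf E)$ there is a unique pair $(\hat v,\Lambda)$ near $(v_*,0)$ in $C_b(\mathbb R;B)\times\mathbb R$ with
$$\partial_t\hat v=\Delta\hat v+F(\hat v,\mathbf z)-\Lambda e .\tag{2.1}$$
It depends smoothly on $\mathbf z$. We call $\Lambda(\mathbf z)$ the *Melnikov function*. Differentiating (2.1) and using the weighted inverse gives
$$|\Lambda(\mathbf z)-\Lambda(\mathbf z')|\le C\sup_te^{-\vartheta|t|}\|\mathbf z(t)-\mathbf z'(t)\|_{\mathbf E}.\tag{2.2}$$

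If $k$ is near $h$ and $\Lambda(\mathcal L(k))=0$, then $u^k$ stays near $\gamma$ forever and so escapes. Thus $h$ minimises the cost under this constraint. The derivative of the constraint at $h$ is $\langle p,\cdot\rangle$, so $h$ is a non-zero multiple of $p$. **From now on we normalise $p=h$.**

Parabolic regularity for the equations of $\gamma$ and $p$ shows that both are smooth. The derivatives of $\gamma$ are bounded, and those of $h$ decay like $e^{-4\vartheta|t|}$.

### 2.2 The sign of the Melnikov function

Let $\Lambda^L(\mathbf z)$ be the value of $\Lambda$ at the model equal to $\mathbf z$ on $[-L,L]$ and to $\mathbf h$ elsewhere.

**Proposition 2.2.** *There are $t_*$ and $\rho_1>0$ such that the following holds for small $\varepsilon$. Suppose $|\!|\!|T_{-h}\mathbf z|\!|\!|\le\rho_1$ on $[-L,L]$. Let $v$ be driven by $\mathbf z$, with $\|v(s)-a\|_B\le\rho_1$ for some $s\in[-L,-L/4]$.*

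1. *If $\Lambda^L(\mathbf z)\ge\varepsilon^3$, then $u$ leaves $\bar G$ before time $L/4$.*
2. *If $\Lambda^L(\mathbf z)\le-\varepsilon^3$, then $u$ stays in $G$ on $[s,L]$, and $\|v(L/4)-a\|_B\le r_0$.*

*Proof.* **Step 1: the initial condition.** By (A4), $v$ is within $C\rho_1$ of $v_*$ on $[s,s+1]$. Let $\tilde v$ equal $v_*$ before $s$ and $v$ after $s+1$, with linear interpolation in between. Since $F$ is affine in $z^\flat$, the interpolation error can be absorbed into that component. Up to time $L$, the function $\tilde v$ is thus driven by a model $\tilde{\mathbf z}$ that is $C\rho_1$-close to $\mathbf h$. This model equals $\mathbf z$ on $[s+1,L]$ and $\mathbf h$ outside $[s,L]$.

By (2.2), $\Lambda:=\Lambda(\tilde{\mathbf z})$ differs from $\Lambda^L(\mathbf z)$ by $O(e^{-\vartheta L/4})=o(\varepsilon^3)$. Let $\hat v$ solve (2.1) for $\tilde{\mathbf z}$. The uniqueness in (A4) gives $\tilde v=\hat v$ up to time $t_*$.

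**Step 2: growth of the difference.** After $t_*$, the difference $y=\tilde v-\hat v$ solves
$$\partial_ty=(\Delta+Df(b)+P(t))y+\Lambda e,\qquad y(t_*)=0 .$$
Fix a small $r_2$, then take $t_*$ large and $\rho_1$ small. As long as $\|y\|_B\le r_2$, we have $\|P\|_{\mathcal L(B,B')}\le Cr_2$. The time-one maps of this equation are then close to $e^{\Delta+Df(b)}$.

In an adapted norm, these maps preserve the cone in which the unstable coordinate dominates. Inside the cone they preserve the sign of that coordinate and multiply it by at least $e^{\lambda/2}$. The vector $y(t_*+1)$ lies in the cone, with the sign of $c_*\Lambda$. So $\|y\|_B$ first reaches $r_2$ at a time $t_1\le C|\log\varepsilon|$. At that time its unstable coordinate has this sign and is of order $r_2$. Before $t_1$, the solution $u$ is close to the closure of $\gamma$, and hence in $G$.

**Step 3: following a branch.** Let $t_*\to\infty$, and let $\rho_1\to0$ so fast that $\hat v-v_*$ and $\Lambda e$ tend to zero uniformly. Then $t_1-t_*\to\infty$. By (A3), the functions $v(t_1+\cdot)$ accumulate only at noiseless solutions that stay within $r_2$ of $b$ for all negative times and are at distance $r_2$ at time zero. These lie on the branch of the unstable manifold selected by the sign of $c_*\Lambda$.

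Consequently, for suitable fixed $t_*$ and $\rho_1$, the solution follows that branch for any prescribed bounded time after $t_1$. By (H1) it either leaves $\bar G$, or comes close to $a$ while staying in $G$. In the second case (A4) keeps it there until time $L$.

The two signs of $\Lambda$ select different branches. For small $\delta>0$, the control $(1-\delta)h$ has $\Lambda<0$ and costs less than $S$, so it does not escape. The negative sign therefore belongs to the branch that returns to $a$. ∎

### 2.3 The expansion

Put $|\!|\!|\mathbf w|\!|\!|_*=\sup_te^{-\vartheta|t|}|\!|\!|\mathbf w(t)|\!|\!|$. For a model with finite norm, let $(y,\Lambda_1(\mathbf w))$ be the solution of growth $\vartheta$ of
$$(\partial_t-\mathcal A)y=Df(\gamma)w-w^\flat-\Lambda_1e .$$
Set $Y=w+y$ and
$$\Lambda_2(\mathbf w)=\tfrac12\langle h,D^2f(\gamma)\,{:}Y\otimes Y{:}\rangle,\qquad {:}Y\otimes Y{:}=w^{(2)}+w\otimes y+y\otimes w+y\otimes y .$$
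Here $w^{(2)}$ is the second-order part of $\mathbf w$, equal to $w\otimes w$ when $d\le1$.

For $\psi\in\{h,\dot h,\ddot h\}$, integration by parts gives
$$\langle\xi,\psi\rangle=\langle Z,(-\partial_t-\Delta)\psi\rangle-\langle Z^\flat,\psi\rangle,\qquad|\langle\xi,\psi\rangle|\le C|\!|\!|\mathbf Z|\!|\!|_* .\tag{2.3}$$
In particular $\Lambda_1(\mathbf Z)=\langle\xi,h\rangle$. For $\mathbf w=\mathbf Z$, the function $Y$ solves $(\partial_t-\mathcal A)Y=\xi-\langle\xi,h\rangle e$.

**Proposition 2.3.** *If $\varepsilon|\!|\!|\mathbf w|\!|\!|\le\rho_1$ on $[-L,L]$, then, with $N=|\!|\!|\mathbf w|\!|\!|_*$,*
$$\big|\Lambda^L(T_h\delta_\varepsilon\mathbf w)-\varepsilon\Lambda_1(\mathbf w)-\varepsilon^2\Lambda_2(\mathbf w)\big|\le C\varepsilon^3N^3+Ce^{-\vartheta L}(\varepsilon N+\varepsilon^2N^2).$$

*Proof.* For $s\in[0,\varepsilon]$ and $j\le3$, the $j$-th derivative in $s$ of $T_h\delta_s\mathbf w(t)$ is bounded on $[-L,L]$ by $C|\!|\!|\mathbf w(t)|\!|\!|^j\le Ce^{j\vartheta|t|}N^j$. Differentiate (2.1) $j$ times and invert in the space of growth $j\vartheta$. By induction, the $j$-th derivative of $(\hat v,\Lambda)$ has norm at most $CN^j$ in that space. This bounds the Taylor remainder.

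At $s=0$ the first two Taylor coefficients are $\Lambda_1$ and $\Lambda_2$, computed with $\mathbf w$ cut off to $[-L,L]$. To remove the cutoff, estimate the differences in growth $2\vartheta$ and $3\vartheta$ respectively. This gives the factor $e^{-\vartheta L}$. ∎

The definition of $\Lambda_2$ also gives $|\Lambda_2(\mathbf w)|\le C|\!|\!|\mathbf w|\!|\!|_*^2$ and
$$\Lambda_2(T_k\mathbf w)=\Lambda_2(\mathbf w)+\beta(k,\mathbf w)+q(k),\qquad|\beta(k,\mathbf w)|\le C\|k\|\,|\!|\!|\mathbf w|\!|\!|_* .\tag{2.4}$$
Here $\beta$ is bilinear in $k$ and $(w,w^\flat)$. The form $q(k)=\Lambda_2(\mathcal L(k))$ is weakly continuous on bounded sets by (A1). On $h^\perp$ we have $Q(k)=\|k\|^2-2q(k)$.

## 3 Local analysis near the optimal control

### 3.1 The zero mode and the quadratic term

Let $\xi^\perp$ be the projection of $\xi$ onto $h^\perp$ and let $\zeta=\langle\xi,\dot h\rangle/\|\dot h\|$. Denote the models of $\xi^\perp$ and $\xi^\circ$ by $\mathbf Z^\perp$ and $\mathbf Z^\circ$.

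**Proposition 3.1.** *Almost surely $\Lambda_2(\mathbf Z^\perp)-\zeta^2/2=\Lambda_2(\mathbf Z^\circ)$. The exponential of this variable lies in $L^{1+c}(\mathbb P)$ for some $c>0$.*

*Proof.* For small $t$ we have $\Lambda(\mathcal L(\theta_th))=0$. The increment $k=\theta_th-h$ satisfies $\langle h,k\rangle=-\|k\|^2/2$. Expanding to second order in $t$ gives $2q(\dot h)=\|\dot h\|^2$, that is, $Q(\dot h)=0$.

Since $Q\ge0$ on $h^\perp$, the vector $\dot h$ lies in the kernel of $Q$. The Gaussian linear functional $\beta(\dot h,\mathbf Z^\circ)$ therefore vanishes on $\{h,\dot h\}^\perp$, and hence almost surely. Now (2.4) gives the identity.

By (H3) and weak continuity, $q(k)\le(1-2c)\|k\|^2/2$ on $\{h,\dot h\}^\perp$ for some $c>0$. Choose $N_0$ with $\mathbb P(|\!|\!|\mathbf Z^\circ|\!|\!|_*\le N_0)\ge1/2$. Borell's inequality and (2.4) yield
$$\mathbb P\big(\Lambda_2(\mathbf Z^\circ)>(1-2c)R^2/2+C(1+R)\big)\le e^{-R^2/2}\qquad(R>0).$$
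Since $(1+c)(1-2c)<1$, the claim follows. ∎

In particular, the constant $K$ in (I.3) is finite. Write $r_\varepsilon=Ke^{-S/\varepsilon^2}$.

### 3.2 The Laplace asymptotics

For $t\in\mathbb R$ let $\mathbf Z^\varepsilon_t=\delta_\varepsilon\mathbf Z(t+\cdot)$. For $\rho\le\rho_1$ define
$$A_t(\rho)=\big\{|\!|\!|T_{-h}\mathbf Z_t^\varepsilon|\!|\!|\le\rho\text{ on }[-L,L]\big\},\qquad \Lambda[t]=\Lambda^L(\mathbf Z^\varepsilon_t)\ \text{ on }A_t(\rho).$$
To fix the time shift, let $\varphi_\varepsilon$ be the centred Gaussian density of variance $\varepsilon^2/\|\dot h\|^2$, and put
$$g(t)=\frac{\varepsilon\langle\xi,\theta_t\dot h\rangle}{\|\dot h\|^2},\qquad\omega(t)=\varphi_\varepsilon(g(t))\,\min(|g'(t)|,2).$$
All these objects are stationary in $t$, and $\omega\le C/\varepsilon$.

**Proposition 3.2.** *For every sufficiently small fixed $\rho$ and all $c_\varepsilon=O(\varepsilon^3)$,*
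$$\mathbb E\big[\omega(0);\,A_0(\rho),\,\Lambda[0]>c_\varepsilon\big]=(1+o(1))\,r_\varepsilon .$$

*Proof.* Shift $\xi$ by $h/\varepsilon$. By the Cameron–Martin theorem, the expectation equals
$$e^{-S/\varepsilon^2}\frac{\|\dot h\|}{\sqrt{2\pi}\,\varepsilon}\,\mathbb E\Big[e^{-\langle\xi,h\rangle/\varepsilon-\zeta^2/2}\,m_\varepsilon;\ \sup_{|t|\le L}\varepsilon|\!|\!|\mathbf Z(t)|\!|\!|\le\rho,\ \Lambda^L(T_h\delta_\varepsilon\mathbf Z)>c_\varepsilon\Big],$$
where $m_\varepsilon=\min(|1-\varepsilon\langle\xi,\ddot h\rangle/\|\dot h\|^2|,2)$.

The event $\sup_{|t|>L}e^{-\vartheta|t|}|\!|\!|\mathbf Z(t)|\!|\!|>1$ has probability at most $\exp(-ce^{2\vartheta L})$. By Cauchy–Schwarz we may discard it. We then have $\varepsilon|\!|\!|\mathbf Z|\!|\!|_*\le\rho$.

Write $\xi=\xi^\perp+\varepsilon x\,h/\|h\|^2$. The variable $x$ is independent of $\xi^\perp$ and has density
$$\frac{\varepsilon}{\sqrt{2\pi}\|h\|}\exp\Big(-\frac{\varepsilon^2x^2}{2\|h\|^2}\Big).$$
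Put $N=|\!|\!|\mathbf Z^\perp|\!|\!|_*$. By (2.3) and (A1), $\varepsilon^2|x|+\varepsilon N\le C\rho$ on our event. Proposition 2.3 and (2.4) give
$$\varepsilon^{-2}\Lambda^L(T_h\delta_\varepsilon\mathbf Z)=x+\Lambda_2(\mathbf Z^\perp)+\mathcal R,$$
with
$$|\mathcal R|\le C\varepsilon|x|(N+\varepsilon|x|)+C\varepsilon(N+\varepsilon|x|)^3+C\varepsilon^{-2}e^{-\vartheta L}.$$
Thus $\mathcal R\to0$ for fixed $(x,\xi^\perp)$. On our event we also have $|\mathcal R|\le C\rho(|x|+N^2)+o(1)$.

As $|\Lambda_2(\mathbf Z^\perp)|\le CN^2$, the constraint $\Lambda^L>c_\varepsilon$ forces $x\ge-\Lambda_2(\mathbf Z^\perp)-C\rho N^2-2$. Integrating $e^{-x-\zeta^2/2}$ over these $x$ gives
$$\exp\big(\Lambda_2(\mathbf Z^\circ)+C\rho N^2+2\big).$$
For small $\rho$ this is integrable, by Proposition 3.1, Hölder's inequality and the Gaussian tail of $N$.

For fixed $x$ and almost every $\xi^\perp$, the restrictions on the size of $\mathbf Z$ hold for all small $\varepsilon$, because $|\!|\!|\mathbf Z(t)|\!|\!|=O(\sqrt{\log|t|})$ as $|t|\to\infty$. Also $m_\varepsilon\to1$. By dominated convergence, $e^{S/\varepsilon^2}$ times the expectation tends to
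$$\frac{\|\dot h\|}{2\pi\|h\|}\,\mathbb E\int_{-\Lambda_2(\mathbf Z^\perp)}^\infty e^{-x-\zeta^2/2}\,dx=K .\qquad∎$$

## 4 Proof of Theorem 1

### 4.1 Counting transitions

**Lemma 4.1.** *For each small $\rho$ there is $\rho^-\in(0,\rho)$ such that the following holds on $\mathcal G_j$, once $\eta$ and then $\varepsilon$ are small enough. All times are taken within $2M$ of $jM$.*

1. *$\int\omega(t)1_{A_t(\rho)}\,dt\le1$.*
2. *If $A_t(\rho^-)$ holds, then $\int_{t-1}^{t+1}\omega(s)1_{A_s(\rho)}\,ds\ge1-o(1)$.*

*Proof.* Let $k$ be as in the definition of $\mathcal G_j$ and put $D(t)=\|k-\theta_th\|$. By (A1), there is $c_1>0$ such that
$$D(t)\le c_1\rho\quad\Longrightarrow\quad A_t(\rho).\tag{4.1}$$
Conversely, $A_t(\rho)$ and the formula in (2.3) give $|\langle k-\theta_th,\theta_th\rangle|\le C\rho$. Since $\|k\|^2\le\|h\|^2+2\eta$, it follows that $D(t)^2\le2\eta+C\rho$. The same formula gives
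$$g(t)=O(D(t)+\sqrt\varepsilon),\qquad g'(t)=1+O(D(t)+\sqrt\varepsilon).$$
Note also that $\|\theta_sh-\theta_th\|$ is comparable to $\min(|s-t|,1)$.

The times at which $A_t(\rho)$ holds therefore lie in an interval of length $O(\sqrt{\rho+\eta})$, on which $\frac12\le g'\le2$. Changing variables to $g$ proves (1).

For (2), take $\rho^-$ and $\eta$ much smaller than $\rho^2$. For a small $c>0$, (4.1) gives $A_s(\rho)$ whenever $|s-t|\le c\rho$. On this interval $g$ increases from below $-c\rho/4$ to above $c\rho/4$. ∎

Fix a small $\rho$, and set $\rho'=\rho^-$ and $\rho''=(\rho')^-$. Choose $\delta\le\rho_1$, $\delta'$ and $R$ from Proposition 1.3 with $\varrho=c_1\rho''$. Finally choose $\eta\le\delta$ small enough for Lemma 4.1.

Call $t$ a *crossing* if $A_t(\rho')$ holds and $\Lambda[t]>\varepsilon^3$. Call $t$ *undecided* if $A_t(\rho'')$ holds, but $|\Lambda[s]|\le\varepsilon^3$ for all $s\in[t-1,t+1]$ at which $A_s(\rho')$ holds.

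**Lemma 4.2.** *An interval $I$ with $L\le|I|\le M$ contains a crossing with probability $(1+o(1))|I|r_\varepsilon$. It contains an undecided time with probability $o(|I|r_\varepsilon)$.*

*Proof.* By Lemma 1.1 and the bound $\omega\le C/\varepsilon$, we may work on a suitable $\mathcal G_j$. By Lemma 4.1(1), the indicator that $I$ contains a crossing is at least
$$\int_I\omega(t)\,1_{A_t(\rho')}1_{\Lambda[t]>\varepsilon^3}\,dt .$$
Proposition 3.2 gives the lower bound.

Now let $t$ be a crossing. By Proposition 2.2, the solution started from $v=a$ at time $t-L/2$ exits before $t+L/4$. Applying the proposition again shows that $\Lambda[s]>-\varepsilon^3$ whenever $|s-t|\le1$ and $A_s(\rho)$ holds. By Lemma 4.1(2),
$$\int_{I+[-1,1]}\omega(s)\,1_{A_s(\rho)}1_{\Lambda[s]>-\varepsilon^3}\,ds\ge1-o(1).$$
Proposition 3.2 gives the upper bound.

An undecided time forces the same inequality with the indicator of $A_s(\rho')\cap\{|\Lambda[s]|\le\varepsilon^3\}$. That integral has expectation $o(|I|r_\varepsilon)$, by subtracting the cases $c_\varepsilon=-2\varepsilon^3$ and $c_\varepsilon=\varepsilon^3$ of Proposition 3.2. ∎

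Let $\sigma$ be the infimum of the positive crossings. Whether $t$ is a crossing depends only on the noise in $[t-L-1,t+L]$. Tile $[0,s/r_\varepsilon]$ by intervals of length $M$, separated by gaps of length $3L$. The crossing events of the long intervals are independent. The probability that some gap contains a crossing is $O(sL/M)$. Hence
$$\mathbb P(r_\varepsilon\sigma>s)\to e^{-s}.\tag{4.2}$$

### 4.2 The exit time

Fix $s>0$ and consider times up to $s/r_\varepsilon$. By Lemmas 1.1 and 4.2 and (A2), with probability tending to one:

* all the relevant events $\mathcal G_j$ hold;
* there is no undecided time;
* $|\!|\!|\delta_\varepsilon\mathbf Z|\!|\!|\le\sqrt\varepsilon$ on $[-M,M]$.

On this event $u$ stays in $G$ until time $M$, and every time in $[L,M]$ is a $\delta$-rest time. We extend these rest times inductively, with gaps at most $L/2$ and with $u$ staying in $G$.

Given a rest time $t_i$, apply Proposition 1.3. In its first alternative we obtain the next rest time. In the second, (4.1) gives $A_t(\rho'')$ for some $t$ with $|t-t_i|\le R$. As $t$ is not undecided, there is $t'$ with $|t'-t|\le1$ such that $A_{t'}(\rho')$ holds and $|\Lambda[t']|>\varepsilon^3$.

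If $t'$ is a crossing, we stop. Otherwise we apply Proposition 2.2(2), starting from a rest time in $[t'-L,t'-L/4]$. It shows that $u$ stays in $G$ until $t'+L$ and that $v(t'+L/4)$ is within $r_0$ of $a$. Since $\|k\|$ is bounded, the interval $[t'+L/4,t'+L/3]$ has a subinterval of length $\sqrt L$ on which the $L^2$-norm of $k$ is $o(1)$. By (A1) and (A4), its right endpoint is a rest time.

The construction stops only within $R+1$ of a crossing. Hence $\tau_\varepsilon\ge\sigma-R-1$. It also supplies the rest time needed to apply Proposition 2.2(1) at crossings arbitrarily close to $\sigma$. Hence $\tau_\varepsilon\le\sigma+L$. Together with (4.2), this proves convergence in law. The argument is uniform over initial points within $r_1$ of $a$.

### 4.3 The mean

Assume (H4). By (A3), after a short fixed time the noiseless flow maps $\bar G$ into a compact set. By continuity and compactness there are finitely many controls $k_i$, each of cost less than $S_0$, and a time $t_1$ with the following property. For every initial point in $G$ there is an $i$ such that, whenever $T_{-k_i}\delta_\varepsilon\mathbf Z$ is small on $[0,t_1]$, the solution exits or comes within $r_1$ of $a$ by time $t_1$.

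By the Cameron–Martin theorem, each such event has probability at least $e^{-(S_0+o(1))/\varepsilon^2}$. Repeating the trial and using the Markov property, the solution exits or comes within $r_1$ of $a$ in time $o(1/r_\varepsilon)$, with probability tending to one. Thus
$$\sup_{x\in G}\mathbb P_x(r_\varepsilon\tau_\varepsilon>2)\le\tfrac12$$
for small $\varepsilon$. Iterating gives uniform exponential tails for $r_\varepsilon\tau_\varepsilon$, so its mean tends to one. ∎

## 5 Proof of Theorem 2

### 5.1 The hypotheses

Put $A=Df$ and $P=2\nabla^2U$. Differentiating $f\cdot\nabla U+|\nabla U|^2=0$ shows that, at a critical point, $f=0$ and
$$A^{\mathsf T}P+PA+P^2=0 .\tag{5.1}$$
By the inertia theorem [OS], $-A$ has the inertia of $P$. This gives the spectral part of (H1). Moreover, $A+P=-P^{-1}A^{\mathsf T}P$, so $b$ has a one-dimensional stable manifold for the field $\nabla U+\ell$.

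Near $b$, the set $\{U<U(b)\}$ has two components. By (5.1), each contains one branch of this stable manifold and one branch of the unstable manifold of $f$. As $U$ decreases along $f$, exactly one of the two components belongs to $\mathcal W$. Its unstable branch tends to $a$, which proves (H1). Its stable branch is an orbit $\gamma$ of $\nabla U+\ell$ from $a$ to $b$.

For $u=u^k$ we have the identity
$$\tfrac12\int_{-\infty}^t|k|^2=2\big(U(u(t))-U(a)\big)+\tfrac12\int_{-\infty}^t|k-2\nabla U(u)|^2 .\tag{5.2}$$
It shows that a solution staying in $\bar G$ has $\nabla U(u)\in L^2$, and hence tends to $a$ or $b$. An escaping solution must therefore hit $\partial\mathcal W$ or tend to $b$. In both cases it costs at least $2(U(b)-U(a))$.

Equality requires $k=2\nabla U(u)$ until the hitting time and $k=0$ afterwards. If the hitting time is finite, the hitting point is not critical, and the solution falls back to $a$. So the only minimiser is $h=2\nabla U(\gamma)$, up to shifts. This proves (H2).

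Noiseless solutions that stay in $\bar G$ tend to $a$ or $b$. From near $b$, an arbitrarily cheap control reaches a branch of the unstable manifold. This proves (H4).

Now evaluate $A$ and $P$ along $\gamma$, and put $\Gamma=h\cdot D^2f(\gamma)$. Differentiating $f\cdot\nabla U+|\nabla U|^2=0$ twice gives
$$\dot P+A^{\mathsf T}P+PA+P^2+\Gamma=0 .\tag{5.3}$$
Integrating the derivative of $Y^k\cdot PY^k$ yields $Q(k)=\|k-PY^k\|^2$. If this vanishes, $Y^k$ is a bounded solution of $\dot Y=(A+P)Y$. Such solutions form the line $\mathbb R\dot\gamma$, so $k\in\mathbb RP\dot\gamma=\mathbb R\dot h$. This proves (H3).

### 5.2 The prefactor

Write $\xi=\dot W$, and let $Y$ solve $dY=AY\,dt+dW$ from time $-\infty$. Then $h(t)\cdot Y_t=\int_{-\infty}^th\cdot dW$. By Proposition 3.1,
$$K=\frac1{\sqrt{2\pi}\|h\|}\,\mathbb E\Big[\varphi_1(\zeta_\infty)\,e^{\frac12\int\Gamma[Y,Y]}\,\Big|\,\langle\xi,h\rangle=0\Big],\qquad \zeta_R=\frac{\int_{-R}^R\dot h\cdot dW}{\int_{-R}^R|\dot h|^2}.\tag{5.4}$$

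**The limit at the saddle.** Let $\hat p$ be a unit left unstable eigenvector at $b$, and put $s_R^2=\int_R^\infty|h|^2$. Then $h(R)h(R)^{\mathsf T}/s_R^2\to2\lambda\hat p\hat p^{\mathsf T}$. By (5.1), $\hat p\cdot P_b^{-1}\hat p=-1/(2\lambda)$. It follows that
$$\Pi=P_b+2\lambda\hat p\hat p^{\mathsf T}$$
is non-negative, with kernel spanned by $P_b^{-1}\hat p$. This is also the limiting direction of $\dot\gamma$. We may thus choose non-negative matrices $\Pi_R\to\Pi$ with kernel $\mathbb R\dot\gamma(R)$.

**Truncation.** We make three changes in (5.4):

* restrict the integral to $[-R,R]$ and replace $\zeta_\infty$ by $\zeta_R$;
* insert the density ratio that changes the law of $Y_{-R}$ to $\mathcal N(0,P(-R)^{-1})$;
* insert the factor $\exp\big(-\frac12Y_R\cdot(\Pi_R-P(R)-h(R)h(R)^{\mathsf T}/s_R^2)Y_R\big)$.

By (5.1), the covariance of $Y_{-R}$ tends to $P_a^{-1}$. So the two inserted factors have the form $\exp(o(1)(1+|Y_{\pm R}|^2))$. Under the conditioning, $Y$ has bounded variance. The total exponent is therefore a Gaussian polynomial of degree two that converges in $L^2$, and its kernel converges in Hilbert–Schmidt norm. The limit is strictly within the range of exponential integrability, by Proposition 3.1. Hence the modified quantity $K_R$ tends to $K$.

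**Evaluation.** Integrating out the noise after time $R$ replaces the conditioning and the factor $(\sqrt{2\pi}\|h\|)^{-1}$ by the Gaussian density of variance $s_R^2$, evaluated at $h(R)\cdot Y_R$. By Itô's formula and (5.3), with integrals over $[-R,R]$,
$$\tfrac12\int\Gamma[Y,Y]=\int PY\cdot dW-\tfrac12\int|PY|^2-\Big[\tfrac12Y\cdot PY\Big]_{-R}^R+\tfrac12\int\operatorname{tr}P .$$
Girsanov's theorem now gives
$$K_R=\frac{\sqrt{\det P(-R)}\;e^{\frac12\int\operatorname{tr}P}}{(2\pi)^{(n+1)/2}s_R}\int_{\mathbb R^n}\tilde{\mathbb E}_y\big[\varphi_1(\zeta_R)\,e^{-\frac12Y_R\cdot\Pi_RY_R}\big]dy .$$
Under $\tilde{\mathbb E}_y$, the process starts from $y$ at time $-R$ and has drift $(A+P)Y$. The variable $\zeta_R$ is still computed from $dW=dY-AY\,dt$.

For fixed noise, change variables from $y$ to $Y_R$. This produces the factor $e^{-\int\operatorname{tr}(A+P)}$. Adding $s\dot\gamma(R)$ to $Y_R$ adds $s\dot\gamma$ to the whole path, and hence adds $s$ to $\zeta_R$. So $\varphi_1$ integrates to one along the kernel of $\Pi_R$. Since $\operatorname{tr}(A+P)-\frac12\operatorname{tr}P=\operatorname{div}\ell$, we obtain
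$$K_R=\frac{\sqrt{\det P(-R)}}{2\pi}\,e^{-\int_{-R}^R\operatorname{div}\ell(\gamma)}\,\frac{|\dot\gamma(R)|}{s_R\sqrt{\det{}'\Pi_R}},$$
where $\det'$ is the product of the non-zero eigenvalues.

Let $\hat e$ be a unit vector in $\ker\Pi$. From $h\cdot\dot\gamma=|h|^2/2$ we get $|\dot\gamma(R)|/s_R\to\sqrt{2\lambda}/(2|\hat p\cdot\hat e|)$. Furthermore,
$$(\hat p\cdot\hat e)^2\det{}'\Pi=\hat p\cdot\operatorname{adj}(\Pi)\hat p=\hat p\cdot\operatorname{adj}(P_b)\hat p=\frac{|\det P_b|}{2\lambda}.$$
By (5.1), $\operatorname{div}\ell$ vanishes at $a$ and $b$, so its integral along $\gamma$ converges. We conclude that
$$K=\frac\lambda{2\pi}\sqrt{\frac{\det P_a}{|\det P_b|}}\;e^{-\int\operatorname{div}\ell(\gamma)} .$$
Theorem 1 completes the proof. ∎

## A Background on models

This appendix records the standard solution theory [DD, TW1] in the form we need.

Fix a smooth function $\chi$ on $[0,\infty)$, equal to $1$ near $0$ and supported in $[0,1]$. For two-sided white noise set
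$$Z(t)=\int_{t-1}^t\chi(t-s)e^{(t-s)\Delta}\xi(s)\,ds ,$$
and define $Z^\flat$ in the same way with $\chi'$ in place of $\chi$. Then $(\partial_t-\Delta)Z=\xi+Z^\flat$. We write $Z^k$ and $Z^{\flat,k}$ when $\xi$ is replaced by $k\in\mathcal H$. Hölder spaces are taken to be the closures of the smooth functions.

**The case $d\le1$.** Take $E=B'=C(\mathbb T^d)$ and $B=C^{1/4}(\mathbb T^d)$. A model is a function $\mathbf z=(z,z^\flat)$ of time with values in $\mathbf E=E\times E$. We set
$$F(v,\mathbf z)=f(v+z)-z^\flat,\qquad|\!|\!|\mathbf z|\!|\!|=\|z\|+\|z^\flat\| .$$

**The case $d=2$.** Let $m=\max(2,\deg f)$ and $\kappa_j=(4m)^j\kappa$, with $\kappa>0$ so small that $\kappa_m\le1/(100m)$. Take $E=C^{-\kappa_1}$, $B=C^{2\kappa_m}$ and $B'=C^{-\kappa_m}$. A model has components $z^\flat\in B'$ and $z^\alpha\in C^{-\kappa_{|\alpha|}}$ for multi-indices $1\le|\alpha|\le m$. These form the Banach space $\mathbf E$. We write $z$ for the components with $|\alpha|=1$, put $z^0=1$, and set
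$$F(v,\mathbf z)=\sum_\alpha\frac{\partial^\alpha f(v)}{\alpha!}z^\alpha-z^\flat,\qquad|\!|\!|\mathbf z|\!|\!|=\|z^\flat\|+\sum_{|\alpha|\ge1}\|z^\alpha\|^{1/|\alpha|}.$$

In both cases $F:B\times\mathbf E\to B'$ is smooth, with derivatives bounded on bounded sets. The dilation $\delta_\varepsilon$ multiplies each component by $\varepsilon$ raised to its degree. The translation $T_k$ adds $Z^k$ to $z$ and $Z^{\flat,k}$ to $z^\flat$, and acts on higher components by the binomial formula. The lift of a control is $\mathcal L(k)=T_k0$.

The random model $\mathbf Z$ consists of $Z$, $Z^\flat$ and, for $d=2$, the Wick powers of $Z$. The Wick constant may be changed by any fixed finite amount. Given a model, the solution is
$$u=z+v,\qquad\partial_tv=\Delta v+F(v,\mathbf z).$$
For $\mathbf z=\delta_\varepsilon\mathbf Z$ this defines the Markov process (I.1). For $\mathbf z=\mathcal L(k)$ it gives (I.2).

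**(A1) Translations.** We have
$$|\!|\!|T_k\mathbf z(t)|\!|\!|\le C\big(|\!|\!|\mathbf z(t)|\!|\!|+\|k\|_{L^2([t-1,t]\times\mathbb T^d)}\big).$$
If $k_j\rightharpoonup k$ and $\mathbf z_j\to\mathbf z$ locally uniformly, then $T_{k_j}\mathbf z_j\to T_k\mathbf z$ locally uniformly. Indeed, $k\mapsto Z^k$ is bounded into $C_tH^1$ and locally compact into $C_tH^s$ for $s<1$. For $d=2$, Besov multiplication and embedding place the product of at most $m$ such factors with an element of $C^{-\kappa_j}$ in $C^{-\kappa_{j+1}}$.

**(A2) The random model.** The process $\mathbf Z$ is stationary and continuous, and $\mathbf Z(t)$ depends only on the noise in $[t-1,t]$. Almost surely, $\mathbf Z(\xi+k)=T_k\mathbf Z(\xi)$ for all $k\in\mathcal H$. The variable $\sup_{[0,1]}|\!|\!|\mathbf Z|\!|\!|$ has Gaussian tails, by (A1) and the generalised Fernique theorem [FO].

We use Borell's inequality [Bo] in the following form. If a set has Gaussian measure at least $1/2$, then its enlargement by the Cameron–Martin ball of radius $R$ has inner measure at least $1-e^{-R^2/2}$.

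**(A3) Well-posedness.** For initial data in $E$ there is a unique maximal mild solution. It depends continuously on the data and the model. For bounded data and models, the existence time is bounded below, and at small positive times $v$ ranges over a precompact subset of $B$.

**(A4) Stability of $a$.** There are $r_0,c,C>0$ such that, if $\|v(s)-a\|_B\le r_0$ and $|\!|\!|\mathbf z|\!|\!|\le r_0$ on $[s,t]$, then $u$ stays in $G$ on $[s,t]$ and
$$\|v(t)-a\|_B\le Ce^{-c(t-s)}\|v(s)-a\|_B+C\sup_{s\le s'\le t}e^{-c(t-s')}|\!|\!|\mathbf z(s')|\!|\!| .$$
Two such solutions driven by the same model approach each other exponentially. In particular, at most one solution stays near $a$ on a negative half-line. These statements follow from variation of constants and (H1).

Combining them with (A3), we fix $r_1,c_0>0$ such that:

* noiseless solutions starting within $r_1$ of $a$ in $E$ stay in $G$ and tend to $a$ uniformly;
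* a solution of (I.2) that stays in this ball on a half-line tends to $a$ at the infinite end;
* reaching the boundary of the ball from $a$ costs at least $c_0$.

## B A family of singular examples

Let $f$ be a polynomial field that satisfies the assumptions of Theorem 2 on $G_0\subset\mathbb R^n$. For instance, take
$$U=\tfrac14(u_1^2-1)^2+\tfrac12u_2^2,\qquad\ell=\psi\,(-\partial_2U,\partial_1U),$$
with $\psi$ any polynomial. Let $d=2$ and $\Delta=\nu\nabla^2$. Split $u=\bar u+\tilde u$ into its spatial mean and the rest, and put $G=\{\bar u\in G_0,\ \|\tilde u\|_E<1\}$.

**Proposition B.1.** *For large $\nu$, (H1)–(H4) hold, with $h$ the spatially constant control of Theorem 2.*

*Proof.* The non-constant Fourier modes are stable for large $\nu$, so (H1) is inherited from the diffusion.

Let $\|k\|\le\|h\|$. While $\bar u\in\bar G_0$ and $\|\nabla\tilde u\|_2\le1$, the energy estimate reads
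$$\tfrac d{dt}\|\nabla\tilde u\|_2^2+\nu\|\nabla^2\tilde u\|_2^2\le C\nu^{-1}\|\tilde k(t)\|_2^2 .\tag{B.1}$$
So $\tilde u$ stays small, and $u$ can escape only if $\bar u$ does. The mean solves the finite-dimensional equation with control $\bar k+r$, where $|r|\le C\|\nabla\tilde u\|_2^2$. By (B.1), $\|r\|\le C\nu^{-3/2}\|\tilde k\|^2$. Escape requires $\|\bar k+r\|\ge\|h\|$, and hence $\|k\|^2\ge\|h\|^2+\frac12\|\tilde k\|^2$. This gives (H2).

The form $Q$ splits into a constant and a mean-zero part. The first is covered by Section 5.1. On the second, $\|\tilde Y\|\le C\|\tilde k\|/\nu$. This gives (H3).

Finally, rescale time by $\nu$ and apply (A3). Noiseless solutions from $\bar G$ then satisfy $\|\nabla\tilde u\|_2\le1/2$ after a time $O(1/\nu)$. By (B.1) and (5.2), they subsequently leave $\bar G$ or tend to $a$ or $b$. Now (H4) follows as in Section 5.1. ∎
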